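\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\meas}{\operatorname{meas}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Sharp joint large deviations]{Sharp joint large deviations for $L$-functions\\ on the critical line}
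\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the joint upper tail of several $L$-functions on the critical line has the order of a product of Gaussian tails, in the range that governs moments. Under the Riemann Hypothesis this holds in every degree, and it proves a conjecture of Inoue and Li on moments of minima, for moduli and arguments and for all exponents. For Dirichlet $L$-functions and $GL(2)$ newforms the lower bounds are unconditional, and so are the upper bounds in a restricted range.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

By Selberg's central limit theorem \cite{Se}, $\log|\zeta(\frac12+it)|$ is asymptotically Gaussian with variance $\frac12\log\log T$ when $t$ is uniform in $[T,2T]$. Bombieri and Hejhal \cite{BH} proved that distinct primitive $L$-functions obeying a zero density estimate are asymptotically independent. That is, for fixed $V_1,\dots,V_r$,
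\begin{equation}\label{BH}
\frac1T\meas\bigg\{t\in[T,2T]:\frac{\log|L_j(\frac12+it)|}{\sqrt{\frac12\log\log T}}>V_j\text{ for all }j\bigg\}
\sim\prod_{j=1}^r\int_{V_j}^\infty e^{-u^2/2}\frac{du}{\sqrt{2\pi}}.
\end{equation}
Moments are produced by the much rarer values with $V_j\asymp\sqrt{\log\log T}$, and one wants to know how much independence survives there.

For one function this range is well understood. Soundararajan \cite{So} and Harper \cite{Ha} bounded the moments of $\zeta$ under the Riemann Hypothesis (RH). Hagen and Heap \cite{HH} proved Radziwi\l\l's conjecture \cite{Ra} that \eqref{BH} holds for $\zeta$ when $0\le V=o(\sqrt{\log\log T})$. For $V\asymp\sqrt{\log\log T}$, the upper bound of Gaussian order is due to Arguin and Bailey \cite{AB} up to the fourth moment, and to Arguin, Bailey and Roberts \cite{ABR} under RH. The lower bound is due to Arguin and Creighton \cite{AC}. Hughes \cite{Hu} obtained both bounds for the argument of one Dirichlet $L$-function, starting from RH.

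For several functions, Inoue and Li \cite{IL} gave bounds that lose a power of $\log T$ at this scale, or a factor $(\log T)^{o(1)}$ under RH. Hagen's mixed moment estimates \cite{H1,H2} give, by Markov's inequality, upper bounds for moduli that lose the factor $V_1\cdots V_r$. Inoue and Li measured independence by the moments of $\min_j|L_j|$. In the remark after their Theorem 2.5 they conjectured the exact order of these moments, and asked whether it can be reached under RH. Finding that order requires removing all of these losses, which we do here.

\begin{theorem}\label{intro}
Let $L_1,\dots,L_r$ be distinct, each being $\zeta$, a primitive Dirichlet $L$-function, or the $L$-function of a holomorphic or weight zero Maa\ss\ cuspidal newform. For every fixed $0<k<1$,
\[
\int_T^{2T}\Big(\min_{1\le j\le r}|L_j(\tfrac12+it)|\Big)^{2k}dt\asymp\frac{T(\log T)^{k^2/r}}{(\log\log T)^{(r-1)/2}},
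\]
and for every sufficiently small fixed $k>0$ and any signs $\epsilon_j\in\{\pm1\}$,
\[
\int_T^{2T}\exp\Big(2k\min_{1\le j\le r}\epsilon_j\Im\log L_j(\tfrac12+it)\Big)dt\asymp\frac{T(\log T)^{k^2/r}}{(\log\log T)^{(r-1)/2}}.
\]
The lower bounds hold for every $k>0$. If $L_1,\dots,L_r$ satisfy RH, so do the upper bounds.
\end{theorem}

\begin{remark}
For the first integral, \cite{IL} gives only upper bounds. Their exponent of $\log T$ is $k^2/r+O(k^3)$ for small $k$, and $k^2/r+\e$ under RH.
\end{remark}

\begin{remark}
These results stop short of the two hardest goals in the subject. They give orders of magnitude and not asymptotic formulas, and they say nothing unconditional in degree three or more. See Section \ref{final}.
\end{remark}

\begin{remark}
Hughes \cite{Hu} quotes recent work of Alp\"oge as establishing RH for Dirichlet $L$-functions. We have not seen that work and do not use it. Granting it, Theorem \ref{intro} holds for Dirichlet $L$-functions and all $k>0$ with no hypothesis.
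\end{remark}

\subsection{Proof sketch and outline of the paper}
We build a short polynomial $D$ such that $|D|^2$ imitates an exponential tilt of the vector of prime sums, conditioned to lie in a unit box. The division of the primes into blocks comes from Harper \cite{Ha} and Radziwi\l\l--Soundararajan \cite{RS}. Localization by polynomials comes from Arguin, Bourgade and Radziwi\l\l\ \cite{FHK}, and for $r=1$ a polynomial of the same shape as $D$ appears in \cite{HH}.

The basic estimate says that any sum over primes with small enough coefficients remains sub-Gaussian under the weight $|D|^2$, with no loss of the factor $(\log\log T)^{-r/2}$ gained by localizing. It controls the error terms of the approximate formula for $\log L$, in the spirit of \cite{Hu}. It also controls Selberg's mollifier, and so shows that zeros off the line stay rare after conditioning on the box. This replaces RH in degrees one and two.

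Section \ref{results} states the general results. Section \ref{approx} treats the approximate formulas and Section \ref{poly} the Dirichlet polynomials. Section \ref{uncond} proves the unconditional large deviation estimates, and Section \ref{cond} the conditional ones and the moment estimates. Section \ref{final} discusses the limits of the results.

\section{\textbf{Definitions and Results}}\label{results}

We work in the class $\mathcal S^\dagger$ of \cite{IL}. A function $F$ belongs to it if the following hold.
\begin{itemize}
\item[(S1)] $F(s)=\sum a_F(n)n^{-s}$, with absolute convergence for $\Re s>1$.
\item[(S2)] Some power of $s-1$ times $F(s)$ is entire of finite order.
\item[(S3)] A completion $\Lambda(s)=Q^s\prod_{l\le k}\Gamma(\alpha_ls+\mu_l)F(s)$, with $Q,\alpha_l>0$ and $\Re\mu_l\ge-\frac12$, satisfies $\Lambda(s)=\omega\overline{\Lambda(1-\bar s)}$ for some $|\omega|=1$.
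\item[(S4)] $\log F(s)=\sum b_F(n)n^{-s}$, where $b_F$ is supported on prime powers and $b_F(n)\ll n^{\vartheta_F}$ for some $\vartheta_F<\frac12$.
\item[(S5)] $\sum_p|b_F(p^\nu)|^2(\log p)^2p^{-\nu}<\infty$ for each $\nu\ge2$.
\end{itemize}
Throughout, $F_1,\dots,F_r\in\mathcal S^\dagger$ and $\bm\theta\in\RR^r$ satisfy two further conditions.
\begin{itemize}
\item[(A1)] The sum $\sum_{p\le x}a_{F_j}(p)\overline{a_{F_l}(p)}/p$ is $n_j\log\log x+O(1)$ with $n_j>0$ if $F_j=F_l$, and is $O(1)$ otherwise.
\item[(A2)] If $F_j=F_l$ with $j\ne l$, then $\theta_j-\theta_l\equiv\pi/2\pmod\pi$.
\end{itemize}
The Ramanujan conjecture is not assumed. We call the functions listed in Theorem \ref{intro} \emph{classical}. They lie in $\mathcal S^\dagger$ and satisfy (A1) with $n_j=1$; see \cite[Section 2]{IL}.

Write
\[
\ell=\log\log T,\qquad\sigma_j^2=\tfrac12n_j\ell,\qquad X_j(t)=\Re e^{-i\theta_j}\log F_j(\tfrac12+it),
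\]
where the logarithm is continued horizontally from $+\infty$, and put $X=(X_1,\dots,X_r)$. We use $\PP_T$ and $\E_T$ for normalized measure and mean on $[T,2T]$. Inequalities between vectors are coordinatewise, and $\|\cdot\|$ is the supremum norm. Implied constants, and the positive constants $c$ and $C$, may depend on the $F_j$ and on fixed parameters such as $K$, $k$ and $\e$. We always take $T$ large.

\subsection{Results for large deviations}
For $\bm V\in[0,\infty)^r$ put
\[
P(T,\bm V)=\PP_T\big(X_j>\sigma_jV_j\text{ for all }j\big),\qquad
G(\bm V)=\prod_{j=1}^r\int_{V_j}^\infty e^{-u^2/2}\frac{du}{\sqrt{2\pi}}.
\]

\begin{theorem}\label{LDu}
Suppose that $F_1,\dots,F_r$ are classical.
\begin{itemize}
\item[(i)] For every $\bm\theta$ and every fixed $K$, we have $P(T,\bm V)\gg G(\bm V)$ when $\|\bm V\|\le K\sqrt\ell$.
\item[(ii)] There is $a_1>0$ such that, for $\bm\theta\in[-\frac\pi2,\frac\pi2]^r$, we have $P(T,\bm V)\asymp G(\bm V)$ when $\|\bm V\|\le a_1\sqrt\ell$.
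\item[(iii)] For $\bm\theta=0$ and fixed $\e>0$, we have $P(T,\bm V)\asymp G(\bm V)$ when $V_1+\dots+V_r\le(\sqrt2-\e)\sqrt\ell$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{LDc}
Suppose that $F_1,\dots,F_r$ satisfy RH. Fix any $K$ and let $\|\bm V\|\le K\sqrt\ell$. Then $P(T,\bm V)\gg G(\bm V)$ for every $\bm\theta$, and
\[
P(T,\bm V)\asymp G(\bm V)\qquad\text{for }\bm\theta\in[-\tfrac\pi2,\tfrac\pi2]^r.
\]
\end{theorem}

\subsection{Moments of $L$-functions}
Let $J_1,\dots,J_s$ be a partition of $\{1,\dots,r\}$ into nonempty sets. Put $h_g=\sum_{j\in J_g}n_j^{-1}$, and fix $k_1,\dots,k_s>0$.

\begin{theorem}\label{mom}
We have
\begin{equation}\label{momeq}
\int_T^{2T}\exp\Big(2\sum_{g=1}^sk_g\min_{j\in J_g}X_j(t)\Big)dt\asymp\frac{T(\log T)^{k_1^2/h_1+\dots+k_s^2/h_s}}{(\log\log T)^{(r-s)/2}}
\end{equation}
in each of the following cases:
\begin{itemize}
\item[(i)] the $F_j$ are classical, $\bm\theta\in[-\frac\pi2,\frac\pi2]^r$, and the $k_g$ are sufficiently small;
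\item[(ii)] the $F_j$ are classical, $\bm\theta=0$, and $k_1+\dots+k_s<1$;
\item[(iii)] the $F_j$ satisfy RH and $\bm\theta\in[-\frac\pi2,\frac\pi2]^r$.
\end{itemize}
If the $F_j$ are all classical, or all satisfy RH, the lower bound holds for all $\bm\theta$ and all $k_g$.
\end{theorem}

For $s=1$, \eqref{momeq} is the estimate conjectured by Inoue and Li, and it contains Theorem \ref{intro}. For $s=r$ and $\bm\theta=0$ it concerns the mixed moments studied in \cite{H1,H2}.

\subsection{Results for Dirichlet polynomials}
Let $Z=(Z_p)$ be independent random variables, uniform on the unit circle, and extend $Z_n$ completely multiplicatively. A \emph{polynomial of height at most $H$} is a sum $A(Z)=\sum_{a,b\le H}c_{a,b}Z_a\overline{Z_b}$. We write $A(t)$ for its value at $Z_p=p^{-it}$. Distinct frequencies $\log(a/b)$ differ by at least $(2H^2)^{-1}$. The mean value theorem of \cite{MV} therefore gives
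\begin{equation}\label{MV}
\frac1{|I|}\int_I|A(t)|^2dt=\big(1+O(T^{-1/2})\big)\E|A|^2\qquad(H\le T^{1/10})
\end{equation}
for every interval $I$ of length at least $T/2$.

Fix an integer $\nu_0\ge3$ with $\nu_0(\frac12-\vartheta_{F_j})\ge2$ for all $j$. Define a vector $Y_p$ and a number $\lambda_p$ by
\[
Y_{p,j}=\Re e^{-i\theta_j}\sum_{\nu\le\nu_0}\frac{b_{F_j}(p^\nu)Z_p^\nu}{p^{\nu/2}},\qquad
\lambda_p=\sum_{j=1}^r\sum_{\nu\ge1}\frac{\nu|b_{F_j}(p^\nu)|}{p^{\nu/2}}.
\]
By (S4), (S5) and (A1) we have $\lambda_p\ll p^{-c}$ and $\sum_{x<p\le x^e}\lambda_p^2\ll1$. Hence, for $R\ge0$,
\begin{equation}\label{lam}
\sum_p\lambda_p^3\ll1,\qquad\sum_{p\le x}\lambda_p^2\min\Big(1,R\frac{\log p}{\log x}\Big)\ll\log(2+R).
\end{equation}
Using (A2) as well, we get
\begin{equation}\label{cov}
\sum_{p\le x}\E[Y_{p,j}Y_{p,l}]=\one_{j=l}\,\tfrac12n_j\log\log x+O(1).
\end{equation}

Put $\eta=1/200$ and $M=\lceil4\log\ell\rceil$, and let $m_0$ be a large integer constant. Set
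\[
y_m=T^{e^{-m}},\qquad B_m=e^{3m/4},\qquad N_m=\lceil e^{4m/5}\rceil,\qquad S_m=\sum_{p\le y_m}Y_p.
\]
Let $U_M=S_M$ and $U_m=S_m-S_{m+1}$ for $m<M$. Let $\cG_m$ be the event that $\|U_n\|\le B_n$ for all $m\le n\le M$.

Fix a smooth $\phi\ge0$ on $\RR^r$ with integral $1$, supported in $\|u\|\le1/(2r)$. Write $E_N(x)=\sum_{0\le a\le N}x^a/a!$. For $w,\kappa\in\RR^r$ define
\begin{gather*}
D_{m,w,\kappa}=\int_{\RR^r}\phi(u)e^{-iu\cdot w}\prod_{n=m}^ME_{N_n}\big((\tfrac12\kappa+iu)\cdot U_n\big)\,du,\\
\cZ_m(\kappa)=\ell^{-r/2}\exp\Big(\frac{\ell-m}4\sum_{j=1}^rn_j\kappa_j^2\Big).
\end{gather*}
For $m\ge m_0$, the polynomial $D_{m,w,\kappa}$ has height at most $\prod_{n\ge m_0}y_n^{\nu_0N_n}\le T^{\eta/2}$.

An \emph{additive function} is a finite sum $Q=\sum_pq_p(Z_p)$ in which each $q_p$ is real, continuous and of mean zero. We measure its size by
\[
\Delta_m(Q)=\sum_p\|q_p\|^2+\sum_{p\le y_m}\lambda_p\|q_p\|.
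\]

\begin{proposition}\label{key}
Fix $K\ge1$. Let $m_0$ be large in terms of $K$ and the $F_j$, and let $T$ be large in terms of $m_0$. Let $m_0\le m\le M$, $w\in\RR^r$, $\|\kappa\|,\|\kappa'\|\le K$ and $D=D_{m,w,\kappa}$. The following hold with constants independent of $m_0$, $m$ and $w$.
\begin{itemize}
\item[(a)] On $\cG_m$ we have $|D|^2\ll e^{\kappa\cdot S_m}(1+\|S_m-w\|)^{-r-1}$. If also $\|S_m-w\|\le1$, then $|D|^2\ge\frac14e^{\kappa\cdot S_m}$.
\item[(b)] For every additive function $Q$,
\[
\E\big[|D|^2e^{\kappa'\cdot S_m+Q}\big]\ll\cZ_m(\kappa+\kappa')\,e^{C\Delta_m(Q)}.
\]
\item[(c)] If $m=m_0$ and $w_j=\sigma_j^2\kappa_j$ for all $j$, then $\E|D|^2\gg\cZ_m(\kappa)$.
\end{itemize}
\end{proposition}

\begin{corollary}\label{bad}
In the same setting, let $Q$ be an additive polynomial of height at most $y_{m-1}^{\nu_0}$ with $\Delta_m(Q)\ll1$. Then
\begin{align}
\E_T\big[|D|^2(1+Q^2)\big]&\ll\cZ_m(\kappa),\label{two}\\
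\E_T\big[|D|^2\one_{|Q|>B_{m-1}}\big]&\ll\cZ_m(\kappa)\exp(-cme^m).\label{high}
\end{align}
If instead $Q$ has height at most $y_M^{\nu_0}$ and $\sum_p\|q_p\|^2\ll\ell$, then
\begin{equation}\label{bottom}
\PP_T(|Q|>B_M)\ll\exp(-c\ell^4).
\end{equation}
\end{corollary}

\section{\textbf{Approximate formulas for $L$-functions}}\label{approx}

\subsection{The logarithm of an $L$-function}
Call $t$ \emph{$m$-regular} if no $F_j$ has a nontrivial zero $\beta+i\gamma$ with
\begin{equation}\label{irr}
\beta-\tfrac12>\frac2{\log y_m},\qquad|t-\gamma|\le\frac{y_m^{3(\beta-1/2)}}{\log y_m}.
\end{equation}

\begin{lemma}\label{formula}
Let $m_0\le m\le M$. There is a set $\cQ_m$ of $3r$ additive polynomials, each of height at most $y_m^{\nu_0}$ and with $\Delta_m(Q)\ll1$, having the following property. Put $\cR_m=e^m+\sum_{Q\in\cQ_m}|Q|$. If $t\in[T,2T]$ is $m$-regular, then $F_j$ has $O(\cR_m(t))$ zeros with $|t-\gamma|\le1/\log y_m$, and
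\[
X_j(t)=S_{m,j}(t)-\cos\theta_j\sum_\rho\log^+\frac1{|\frac12+it-\rho|\log y_m}+O(\cR_m(t)).
\]
Here $\rho$ runs over the nontrivial zeros of $F_j$. The constants depend only on the $F_j$.
\end{lemma}

\begin{proof}
Let $F=F_j$, $y=y_m$ and $s=\frac12+it$. Regularity means that Selberg's abscissa $\sigma_{y,t}(F)$ equals $\frac12+4/\log y$. In this case \cite[Theorem 3.1]{IL}, with $H=1$, states that
\begin{gather*}
\log F(s)=\sum_{n\le y^2}\frac{b_F(n)v_1(n)}{n^s}+\sum_{|s-\rho|\le1/\log y}\log\big((s-\rho)\log y\big)+O(R),\\
R=\Big|\sum_{n\le y^3}\frac{b_F(n)v_2(n)}{n^s}\frac{\log n}{\log y}\Big|+\frac{\log T}{\log y}.
\end{gather*}
The weights $v_1,v_2$ take values in $[0,1]$ and do not depend on $t$, and $v_1(n)=1$ for $n\le y$. The arguments in the sum over zeros lie in $[-\pi,\pi]$. The number of zeros with $|t-\gamma|\le1/\log y$ is $O(R)$, as shown in the proof of \cite[Lemma 3.11]{IL}.

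The powers $p^\nu$ with $\nu>\nu_0$ contribute $O(1)$ to both sums over $n$, so we discard them. For each $j$ we put three polynomials into $\cQ_m$. One is the real part of $e^{-i\theta_j}$ times the first sum, minus $S_{m,j}$. The other two are the real and imaginary parts of the sum in $R$. All three involve only $p\le y^3$ and satisfy $\|q_p\|\ll\lambda_p\log p/\log y$. Now apply \eqref{lam}.
\end{proof}

\subsection{Mollifiers and mean values}
In this subsection the $F_j$ are classical. Fix a smooth $W_0$ that equals $1$ on $[0,\eta/4]$ and vanishes beyond $\eta/2$. Write $1/F_j(s)=\sum\mu_j(n)n^{-s}$, and put
\begin{gather*}
\cM_j(s)=\sum_n\frac{\mu_j(n)}{n^s}W_0\Big(\frac{\log n}{\log T}\Big),\qquad H_j=F_j\cM_j-1,\\
\cN(t)=\sum_{j=1}^r\int_\RR|H_j(\tfrac12+it+i\tau)|^2\frac{\log T\,d\tau}{(1+\tau^2\log^2T)^3}.
\end{gather*}

\begin{lemma}\label{detect}
Let $m_0\le m\le M$ and $t\in[T,2T]$. If $\cN(t)\le\exp(\eta e^m/2)$, then $t$ is $m$-regular.
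\end{lemma}

\begin{proof}
The Dirichlet coefficients of $H_j$ vanish for $n\le x=T^{\eta/4}$. So the function
\[
f(s)=x^{s-1/2}H_j(s)\,\frac{s-1}s\,\big(1+(s-\tfrac12-it)\log T\big)^{-3}
\]
is holomorphic and $O_T(|s|^{-2})$ in $\Re s\ge\frac12$. By Cauchy's formula and the Cauchy--Schwarz inequality,
\[
|f(\beta+i\gamma)|^2\le\frac{\cN(t)}{4\pi R},\qquad R=(\beta-\tfrac12)\log T>0.
\]
Suppose that $\beta+i\gamma$ is a zero of $F_j$ satisfying \eqref{irr}. Then $H_j(\beta+i\gamma)=-1$, $R>2e^m$, $\gamma\asymp T$ and $|t-\gamma|\log T\le R\exp(3Re^{-m})$. It follows that
\[
\cN(t)\gg R^{-5}\exp\big((\tfrac12\eta-18e^{-m})R\big).
\]
Since $m_0$ is large, this forces $\cN(t)>e^{\eta R/4}>\exp(\eta e^m/2)$.
\end{proof}

For $u\in\RR$ define the finite random Euler product
\[
F(u;Z)=\exp\Big(\sum_{p\le T^2}\sum_{\nu\ge1}b_F(p^\nu)Z_p^\nu\,p^{-\nu(\frac12+\frac{1+iu}{\log T})}\Big).
\]

\begin{lemma}\label{mean}
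Let $F$ be classical, and let $A$ be a polynomial of height at most $T^\eta$. For every fixed $B$,
\[
\frac1T\int_{T/2}^{3T}|F(\tfrac12+it)A(t)|^2dt\ll\int_\RR\frac{\E|F(u;Z)A(Z)|^2}{(1+|u|)^B}\,du+T^{-1/20}\,\E|A|^2.
\]
\end{lemma}

\begin{proof}
Let $F$ have degree $d\le2$ and conductor $q$, and write $F(s)=\chi(s)\overline{F(1-\bar s)}$. Put $s=\frac12+it$ and $x=\sqrt q\,(t/2\pi)^{d/2}$. Fix an even smooth $f\ge0$ of integral $1$, supported in $[-\eta/2,\eta/2]$, and let $\tilde f(z)=\int f(\xi)T^{z\xi}d\xi$. Consider
\[
\Sigma=\frac1{2\pi i}\int_{(2)}F(s+z)x^z\tilde f(z)\frac{dz}z
=\sum_n\frac{a_F(n)}{n^s}\int_{\log(n/x)/\log T}^\infty f(\xi)\,d\xi.
\]
Move the contour to $\Re z=-1/\log T$. The rapid decay of $\tilde f$ makes the range $|z|>T^{1/20}$ and the pole of $\zeta$ negligible. In the remaining range, Stirling's formula gives $\chi(s+z)=\chi(s)x^{-2z}(1+O(T^{-9/10}))$. The convexity bound and the substitution $z\mapsto-z$ then give
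\[
F(s)=\Sigma+\chi(s)\overline\Sigma+O(T^{-1/3}).
\]
We have $\log x=\frac d2\log T+O(1)$, and Sobolev's inequality in the variable $\log x$ removes its dependence on $t$. It therefore suffices to treat, in place of $F$, the sums
\[
\Sigma_W(t)=\sum_na_F(n)n^{-1/2-it}\,W(\log n/\log T),
\]
where $W$ vanishes beyond $d/2+\eta$ and has bounded derivatives of each order.

Insert a smooth compactly supported majorant $\omega(t/T)$ and expand the square. The diagonal terms give $\hat\omega(0)\E|\Sigma_WA|^2$. Each pair of frequencies of $A$ leaves an off-diagonal sum
\[
\sum_{h\ne0}\ \sum_{\alpha n-\beta n'=h}\frac{a_F(n)\overline{a_F(n')}}{\sqrt{nn'}}\,W\Big(\frac{\log n}{\log T}\Big)W\Big(\frac{\log n'}{\log T}\Big)\,\hat\omega\Big(T\log\Big(1+\frac h{\beta n'}\Big)\Big)
\]
with coprime $\alpha,\beta\le T^{2\eta}$. For $d=1$ this is negligible.

For $d=2$, localize smoothly to $\alpha n\asymp\beta n'\asymp N\ll T^{1+3\eta}$. Only $|h|\le NT^{\e-1}$ matters. For each such $h$ the weight is $\sqrt{\alpha\beta}/N$ times $\Psi(\alpha n/N,\beta n'/N)$, where $\Psi$ is supported in a fixed compact subset of $(0,\infty)^2$ and has bounded derivatives. For such $\Psi$, Harcos \cite[Theorem 1]{Hc} proved that
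\[
\sum_{\alpha n-\beta n'=h}a_F(n)\overline{a_F(n')}\,\Psi\Big(\frac{\alpha n}N,\frac{\beta n'}N\Big)\ll N^{9/10+\e},
\]
uniformly in $\alpha$, $\beta$ and $h\ne0$. Since $A$ has at most $T^{2\eta}$ frequencies, the off-diagonal total is
\[
\ll T^{4\eta-1+\frac9{10}(1+3\eta)+3\e}\,\E|A|^2\ll T^{-1/20}\,\E|A|^2.
\]

Finally, write $W(\xi)=\int\widetilde W(u)e^{-(1+iu)\xi}du$ for $\xi\ge0$, with $\widetilde W$ rapidly decreasing. Then $\Sigma_W(Z)=\int\widetilde W(u)F(u;Z)\,du$, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{\textbf{Proofs of results for Dirichlet polynomials}}\label{poly}

\begin{lemma}\label{prime}
Let $z\in\mathbb C^r$ be bounded, and let $q_p$ be real with mean zero. Put $\delta_p=\lambda_p^3+\lambda_p\|q_p\|+\|q_p\|^2$. Then
\[
\big|\E\,e^{z\cdot Y_p+q_p}\big|\le\exp\big(\tfrac12\Re\E(z\cdot Y_p)^2+C\delta_p\big).
\]
\end{lemma}

\begin{proof}
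If $\|q_p\|>1$, this follows from the trivial bound, since $\lambda_p\ll1$. Otherwise, Taylor's theorem shows that the expectation is $1+a$ with $a=\frac12\E(z\cdot Y_p)^2+O(\delta_p)$. Now use $|1+a|\le\exp(\Re a+|a|^2/2)$ and $|a|^2\ll\delta_p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We use the elementary bounds
\begin{equation}\label{taylor}
|E_N(x)-e^x|\le e^{-N+e|x|},\qquad|E_N(x)|\le e^{|x|}.
\end{equation}

(a) The ratio $N_n/B_n$ is large for $n\ge m_0$. So on $\cG_m$, \eqref{taylor} gives
\[
\prod_{n=m}^ME_{N_n}(z\cdot U_n)=e^{z\cdot S_m}(1+\e(z)),
\]
where $\e(z)$ is entire and is $O(e^{-N_m/2})$ for $\|z\|\le K+2$. Thus
\[
D=e^{\kappa\cdot S_m/2}\int\phi(u)\big(1+\e(\tfrac12\kappa+iu)\big)e^{iu\cdot(S_m-w)}du.
\]
Cauchy's estimates and integration by parts give the upper bound. If $\|S_m-w\|\le1$, the real part of the integral is at least $\cos\frac12-O(e^{-N_m/2})\ge\frac12$.

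(b) Write $|D|^2$ as a double integral over $u,u'$, and put $z=\kappa+\kappa'+i(u-u')$. Let $I_n$ be the set of primes occurring in $U_n$, and let $Q_n=\sum_{p\in I_n}q_p$. The expectation of the integrand factors. The primes $p>y_m$ contribute at most $\exp(\frac12\sum\|q_p\|^2)$, and the block $I_n$ contributes
\[
A_n=\E\Big[E_{N_n}\big((\tfrac12\kappa+iu)\cdot U_n\big)E_{N_n}\big((\tfrac12\kappa-iu')\cdot U_n\big)e^{\kappa'\cdot U_n+Q_n}\Big].
\]
Put
\[
\beta_n=\exp\Big(\sum_{p\in I_n}\big(\tfrac12\Re\E(z\cdot Y_p)^2+C\delta_p\big)\Big)
\]
with $C$ large. By Lemma \ref{prime}, $|\E\,e^{z\cdot U_n+Q_n}|\le\beta_n$. By \eqref{taylor},
\[
\big|A_n-\E\,e^{z\cdot U_n+Q_n}\big|\le2e^{-N_n}\sum_{j,\pm}\E\,e^{\pm C'U_{n,j}+Q_n}
\]
for some $C'=C'(K,r)$. Lemma \ref{prime} bounds the right side by
\[
\beta_n\exp\Big(-N_n+O\Big(1+\sum_{p\in I_n}\lambda_p^2\Big)\Big)\le\beta_ne^{-N_n/2}.
\]
Here we used that $\sum_{I_n}\lambda_p^2\ll1$ for $n<M$, while $\sum_{I_M}\lambda_p^2\ll\ell$ and $N_M\ge\ell^3$. Multiplying over the blocks gives
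\begin{equation}\label{prod}
\prod_{n=m}^MA_n=\prod_{n=m}^M\E\,e^{z\cdot U_n+Q_n}+O\Big(e^{-N_m/2}\prod_{n=m}^M\beta_n\Big).
\end{equation}
Since $\log\log y_m=\ell-m\ge\ell/2$, the estimates \eqref{lam} and \eqref{cov} give
\begin{equation}\label{gauss}
\prod_{n=m}^M\beta_n\ll\ell^{r/2}\cZ_m(\kappa+\kappa')\exp\big(-c\ell\|u-u'\|^2+C\Delta_m(Q)\big).
\end{equation}
Integration over $u$ and $u'$ proves (b).

(c) Take $Q=0$ and $\kappa'=0$, and put $\Phi(u)=\int\phi(u+u')\phi(u')\,du'$. By \eqref{prod} and \eqref{gauss},
\[
\E|D|^2=\int\Phi(u)e^{-iu\cdot w}\,\E\,e^{(\kappa+iu)\cdot S_m}\,du+O\big(e^{-N_m/2}\cZ_m(\kappa)\big).
\]
Taylor expansion at each prime gives $\E\,e^{\kappa\cdot S_m}\asymp\ell^{r/2}\cZ_m(\kappa)$.

Under the probability measure with density proportional to $e^{\kappa\cdot S_m}$, the vectors $Y_p$ are still independent and bounded. Their means become $\E[Y_p(\kappa\cdot Y_p)]+O(\lambda_p^3)$, and their covariances change by $O(\lambda_p^3)$. So $S_m$ has mean $w+O(m_0)$ and covariance matrix $\operatorname{diag}(\sigma_j^2)+O(m_0)$. By Lindeberg's theorem, the vector with coordinates $(S_{m,j}-w_j)/\sigma_j$ tends to a standard Gaussian, uniformly in $\kappa$.

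Substitute $u_j=x_j/\sigma_j$, and use \eqref{gauss} for dominated convergence. The integral above is then asymptotic to
\[
(2\pi)^{r/2}\,\Phi(0)\,\E\,e^{\kappa\cdot S_m}/(\sigma_1\cdots\sigma_r)\gg\cZ_m(\kappa).
\]
For large $m_0$ this dominates the error term.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bad}]
For an integer $n\ge1$ we have $Q^{2n}\le(4n)^n\cosh(\sqrt n\,Q)$ and $\Delta_m(\pm\sqrt n\,Q)\ll n$. Proposition \ref{key}(b) therefore gives
\[
\E[|D|^2Q^{2n}]\ll(Cn)^n\cZ_m(\kappa).
\]
For $n\le e^{m-1}/(20\nu_0)$ we may apply \eqref{MV} to $DQ^n$. The case $n=1$, together with the bound for $\E|D|^2$, gives \eqref{two}. Markov's inequality with the largest such $n$ gives \eqref{high}.

For the last assertion, Hoeffding's inequality gives $\E\,Q^{2n}\le(Cn\ell)^n$. Take $n=\lfloor e^M/(10\nu_0)\rfloor$, and note that $n\ell/B_M^2\ll1/\ell$.
\end{proof}

\section{\textbf{Proof of Theorem \ref{LDu}}}\label{uncond}

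We apply Proposition \ref{key} with its parameter $K$ large enough to cover all the tilts below. Let $e_j$ be the $j$th coordinate vector.

\begin{lemma}\label{weighted}
Let the $F_j$ be classical, let $\kappa$ be bounded, and let $m_0\le m\le M$. With constants independent of $m_0$, $m$ and $w$,
\begin{equation}\label{Nmean}
\E_T\,\cN\ll1,\qquad\E_T\big[|D_{m,w,\kappa}|^2\cN\big]\ll\cZ_m(\kappa).
\end{equation}
If $\theta_j=0$, then also
\begin{equation}\label{Fmean}
\E_T\big[|F_j(\tfrac12+it)|^2|D_{m,w,\kappa-2e_j}|^2\big]\ll e^{Cm}\cZ_m(\kappa).
\end{equation}
\end{lemma}

\begin{proof}
By the convexity bound, the range $|\tau|>T/2$ contributes $O(1/T)$ to $\cN$. For $|\tau|\le T/2$, apply Lemma \ref{mean} to $A(t)=\cM_j(\frac12+it)D_{m,w,\kappa}(t-\tau)$. In the random model, $\cM_j=\int\widetilde W_0(u')F_j(u';Z)^{-1}du'$. So it is enough to bound $\E[|D_{m,w,\kappa}|^2e^Q]$, where $Q$ is obtained from $2\log|F_j(u;Z)/F_j(u';Z)|$ by the rotation $Z_p\mapsto Z_pp^{-i\tau}$. Here
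\[
\|q_p\|\ll\lambda_p\min\big(1,|u-u'|\log p/\log T\big),
\]
so $\Delta_m(Q)\ll\log(2+|u-u'|)$ by \eqref{lam}. Proposition \ref{key}(b) gives the bound $(2+|u-u'|)^C\cZ_m(\kappa)$, which is integrable against the rapidly decreasing weights in $u$ and $u'$. The term $T^{-1/20}\E|A|^2$ is negligible, because $\cM_j\ll T^\eta$. This proves the second estimate in \eqref{Nmean}. The first follows in the same way from Lemma \ref{prime}.

For \eqref{Fmean}, apply Lemma \ref{mean} to $A=D_{m,w,\kappa-2e_j}$, and write $|F_j(u;Z)|^2=e^{2S_{m,j}+Q}$. For $p\le y_m$ we have
\[
\|q_p\|\ll\lambda_p\min\big(1,(1+|u|)\log p/\log T\big)+p^{-2},
\]
and for $y_m<p\le T^2$ we have $\|q_p\|\ll\lambda_p$. So $\Delta_m(Q)\ll m+\log(2+|u|)$. Now use Proposition \ref{key}(b) with $\kappa'=2e_j$.
\end{proof}

\begin{proof}[Proof of (i)]
We first show that there is a constant $C_0$ such that, uniformly for $\|w\|\ll\ell$,
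\begin{equation}\label{local}
\PP_T(\|X-w\|\le C_0)\gg\ell^{-r/2}\exp\Big(-\sum_{j=1}^r\frac{w_j^2}{2\sigma_j^2}\Big).
\end{equation}
Let $m=m_0$, $\kappa_j=w_j/\sigma_j^2$, $D=D_{m,w,\kappa}$ and $\cZ=\cZ_m(\kappa)$. Give $[5T/4,7T/4]$ the measure $|D(t)|^2dt/T$. By \eqref{MV} and Proposition \ref{key}(c), its mass is at least $c_0\cZ$, with $c_0$ independent of $m_0$.

Apply \eqref{two} to the coordinates of $U_n$ for $n<M$, and to those of $U_M/\ell$. This shows that the complement of $\cG_m$ has mass $O((B_m^{-2}+\ell^{-4})\cZ)$. By \eqref{Nmean}, the set where $27\,\cN>\exp(\eta e^m/2)$ has mass $O(\exp(-\eta e^m/2)\cZ)$. Fix $m_0$ so large that these two sets together have mass at most $c_0\cZ/4$.

On $\cG_m$, if $S_m\in w+x+[0,1)^r$ with $x\in\ZZ^r$, then Proposition \ref{key}(a) gives
\[
|D|^2\ll(1+\|x\|)^{-r-1}|D_{m,w+x,\kappa}|^2.
\]
So the part of $\cG_m$ where $\|S_m-w\|>C_1$ has mass $O(\cZ/C_1)$. Take $C_1$ large and remove all three sets. There remains a set $\mathcal A$ of mass at least $c_0\cZ/2$, on which $\|S_m-w\|\le C_1$ and $|D|^2\ll e^{\kappa\cdot w}$.

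Put $\delta=1/\log T$. For $0\le\tau\le\delta$ we have $\cN(t+\tau)\le27\,\cN(t)$. By Lemma \ref{detect}, $t+\tau$ is therefore $m$-regular for every $t\in\mathcal A$. Apply Lemma \ref{formula} at $t+\tau$ and average over $\tau$. Every zero that occurs has ordinate within $1/\log y_m$ of $t$ or of $t+\delta$, and contributes $O(m)=O(1)$ to the average. Hence
\begin{multline*}
\frac1\delta\int_0^\delta\|X(t+\tau)-S_m(t)\|\,d\tau\ll\cR_m(t)+\cR_m(t+\delta)\\
+\frac1\delta\int_0^\delta\big(\cR_m(t+\tau)+\|S_m(t+\tau)-S_m(t)\|\big)\,d\tau.
\end{multline*}
For fixed $\tau$, each polynomial on the right is additive with $\Delta_m\ll1$. By \eqref{two}, the right side has integral $O(\cZ)$ against our measure.

By Markov's inequality, there are $C_0$ and $\tau$ such that $\|X(t+\tau)-w\|\le C_0$ on a subset of $\mathcal A$ of mass at least $c_0\cZ/4$. That subset has Lebesgue measure $\gg T\cZ e^{-\kappa\cdot w}$, which proves \eqref{local}.

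Now sum \eqref{local} over the centres $w_j=\sigma_jV_j+(2C_0+1)(x_j+1)$, where $x_j$ is an integer with $0\le x_j\le\sigma_j/(1+V_j)$. The boxes are disjoint and lie in the required orthant, and $w_j^2/\sigma_j^2=V_j^2+O(1)$. So
\[
P(T,\bm V)\gg\prod_{j=1}^r\frac{e^{-V_j^2/2}}{1+V_j}\asymp G(\bm V).\qedhere
\]
\end{proof}

For the upper bounds, let $\kappa$ be bounded with $\kappa_j\ge\ell^{-1/2}$, and put $|\kappa|=\sum_j\kappa_j$. We shall prove that, uniformly for \emph{all} $v\in\RR^r$,
\begin{equation}\label{upper}
\PP_T(X>v)\ll\frac{\cZ_0(\kappa)\,e^{-\kappa\cdot v}}{\kappa_1\cdots\kappa_r}.
\end{equation}
In case (ii) we do so for $|\kappa|$ small, and in case (iii) for $|\kappa|\le2-\e$. The choice $v_j=\sigma_jV_j$ and $\kappa_j=\max(V_j/\sigma_j,\ell^{-1/2})$ then gives $P(T,\bm V)\ll G(\bm V)$.

Two observations will be used in both cases. By Proposition \ref{key}(a), for any event $\mathcal B\subset\cG_m$ and any bounded real vector $\kappa'$,
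\begin{equation}\label{box}
\PP_T\big(\mathcal B,\ S_m\in w+[0,1)^r\big)\ll e^{-\kappa'\cdot w}\,\E_T\big[|D_{m,w,\kappa'}|^2\one_{\mathcal B}\big].
\end{equation}
Also, for $b\ge0$,
\begin{equation}\label{sum}
\sum_{\substack{w\in v+\ZZ^r\\ w_j\ge v_j-b\text{ for all }j}}e^{-\kappa\cdot w}\ll\frac{e^{-\kappa\cdot v+b|\kappa|}}{\kappa_1\cdots\kappa_r}.
\end{equation}

\begin{proof}[Proof of (ii)]
Call $m\in[m_0,M]$ \emph{good} for $t$ if $\cG_m$ holds, $|Q(t)|\le B_m$ for all $Q\in\cQ_m$, and $\cN(t)\le\exp(\eta e^m/2)$.

Let $\mathcal E$ be the set of $t$ for which no $m$ is good. By \eqref{bottom} and \eqref{Nmean}, $\PP_T(\mathcal E)\ll\exp(-c\ell^4)$. Classical $L$-functions satisfy Selberg's density estimate $N(\sigma,T)\ll T^{1-c(\sigma-1/2)}\log T$; see \cite{Se,Fu,BLTZ}. So \cite[Theorem 2.4]{IL} gives the crude bound
\begin{equation}\label{crude}
\E_T\,e^{aX_j}\ll(\log T)^C
\end{equation}
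for some fixed $a>0$. If $2|\kappa|\le a$, then $e^{2\kappa\cdot X}\le1+\sum_je^{aX_j}$. The Cauchy--Schwarz inequality gives
\[
\PP_T(\mathcal E,\ X>v)\le e^{-\kappa\cdot v}\,\E_T[e^{\kappa\cdot X}\one_{\mathcal E}]\ll e^{-\kappa\cdot v}\exp(-c\ell^4),
\]
which is acceptable in \eqref{upper}.

Let $\mathcal B_m$ be the event that $X>v$ and that $m$ is the least good index. Since $\cos\theta_j\ge0$, Lemmas \ref{formula} and \ref{detect} show that $S_{m,j}\ge v_j-C_2e^m$ on $\mathcal B_m$. Here $C_2$ depends only on the $F_j$.

If $m>m_0$, then $m-1$ is not good. So on $\mathcal B_m$, either a coordinate of $U_{m-1}$ or a member of $\cQ_{m-1}$ exceeds $B_{m-1}$ in modulus, or $\cN>\exp(\eta e^{m-1}/2)$. Combining \eqref{box}, \eqref{sum}, \eqref{high} and \eqref{Nmean}, we obtain
\begin{equation}\label{level}
\PP_T(\mathcal B_m)\ll\frac{\cZ_0(\kappa)e^{-\kappa\cdot v}}{\kappa_1\cdots\kappa_r}\,\exp(C_2|\kappa|e^m)\Big(\exp(-cme^m)+\exp(-\tfrac12\eta e^{m-1})\Big).
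\end{equation}
For the fixed index $m=m_0$ the same bound follows from \eqref{two}. The sum over $m$ is bounded as soon as $C_2|\kappa|\le\eta/6$, and this proves \eqref{upper}.
\end{proof}

\begin{proof}[Proof of (iii)]
Here we use the second moment directly, as in \cite{HRS,AB,HH}. By \eqref{bottom}, the complement of $\cG_M$ has probability $O(\exp(-c\ell^4))$. Lemma \ref{mean} with $A=1$ gives \eqref{crude} with $a=2$. Since $|\kappa|\le2-\e$, H\"older's inequality disposes of this complement.

Let $P_{m,w}$ be the probability that $X>v$, that $m\ge m_0$ is least such that $\cG_m$ holds, and that $S_m\in w+[0,1)^r$. Here $w\in v+\ZZ^r$. By \eqref{box} and Corollary \ref{bad},
\[
P_{m,w}\ll\cZ_0(\kappa)\,e^{-\kappa\cdot w}\exp(-ce^m).
\]
Put $b=\max(0,v_1-w_1,\dots,v_r-w_r)$. Suppose that $b=v_j-w_j>0$. On our event we have $1\le|F_j(\frac12+it)|^2e^{-2v_j}$. So \eqref{box} with $\kappa'=\kappa-2e_j$, together with \eqref{Fmean}, gives
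\[
P_{m,w}\ll\cZ_0(\kappa)\,e^{-\kappa\cdot w}e^{Cm-2b}.
\]
This also holds when $b=0$, by the first bound. The geometric mean of the two bounds, with weights $\e/4$ and $1-\e/4$, gives
\[
P_{m,w}\ll\cZ_0(\kappa)\,e^{-\kappa\cdot w}e^{-m-(2-\e/2)b}.
\]
Sum over the $w$ with a given $b$ using \eqref{sum}, and then over $b$ and $m$. This proves \eqref{upper}.
\end{proof}

\section{\textbf{Proofs of Theorem \ref{LDc} and Theorem \ref{mom}}}\label{cond}

\begin{proof}[Proof of Theorem \ref{LDc}]
Under RH every $t$ is $m$-regular. We may therefore set $\cN=0$ in the proofs of Theorem \ref{LDu}(i) and (ii). Those proofs used the classical hypothesis only through $\cN$ and \eqref{crude}. The lower bound follows at once.

For the upper bound, \cite[Theorem 2.5]{IL} gives \eqref{crude} for every fixed $a>0$. The last exponential in \eqref{level} is now absent, and
\[
\sum_m\exp\big(C_2|\kappa|e^m-cme^m\big)\ll1
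\]
for all bounded $\kappa$. Hence \eqref{upper} holds for all bounded $\kappa$ with $\kappa_j\ge\ell^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mom}]
For $x\in\RR^s$, let $\Theta(x)$ be the probability that $X_j>x_g$ for all $g$ and all $j\in J_g$. The left side of \eqref{momeq} equals
\[
T\int_{\RR^s}\Theta(x)\prod_{g=1}^s2k_ge^{2k_gx_g}\,dx.
\]
Write $x_g=k_g\ell/h_g+\xi_g\sqrt\ell$, and put $\mathcal I=(\log T)^{\sum_gk_g^2/h_g}$.

For $\|\xi\|\le1$, the lower bounds in Theorems \ref{LDu} and \ref{LDc} give
\[
\Theta(x)\prod_ge^{2k_gx_g}\gg\ell^{-r/2}\exp\Big(\sum_g\Big(2k_gx_g-\frac{h_gx_g^2}\ell\Big)\Big)\gg\ell^{-r/2}\,\mathcal I.
\]
Since $dx=\ell^{s/2}d\xi$, this proves the lower bound.

For the upper bound, apply \eqref{upper} with
\[
\kappa_j=\frac2{n_j}\Big(\frac{k_g}{h_g}+\frac{\operatorname{sgn}\xi_g}{\sqrt\ell}\Big)\qquad(j\in J_g).
\]
Then $|\kappa|=2\sum_gk_g+o(1)$, so this choice is admissible in each of the three cases. A direct calculation gives
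\begin{equation}\label{conc}
\Theta(x)\prod_ge^{2k_gx_g}\ll\ell^{-r/2}\,\mathcal I\,\exp\Big(-2\sum_gh_g|\xi_g|\Big).
\end{equation}
Integrating over $x$ completes the proof.
\end{proof}

\section{\textbf{Concluding remarks}}\label{final}

\subsection{The constant factors cannot be removed}
Let $\chi$ be the nontrivial character modulo $4$, and assume RH for $\zeta(s)$ and $L(s,\chi)$. Their mean squares are asymptotic to $\log T$ and $\frac12\log T$. By Motohashi's theorem \cite{Mo}, the mean square of their product is asymptotic to $\frac14(\log T)^2$, which is half of what exact independence would give. By \eqref{conc}, all three means come from thresholds $\ell+O(\sqrt\ell)$. So the joint tail is not uniformly asymptotic to the product of the two separate tails in this range. In particular, $\asymp$ cannot be replaced by $\sim$ in Theorem \ref{LDc}.

\subsection{Other directions}
The conjecture in \cite{IL} is stated without an explicit range for $\bm\theta$, and some restriction is necessary. For $r=1$, $F_1=\zeta$, $\theta_1=\pi$ and $k\ge\frac12$, the integral diverges at the zeros on the critical line. When some $\cos\theta_j$ is negative, we have proved the conjectured lower bound. An upper bound would depend on how often zeros cluster, and we have not obtained one.

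\subsection{Higher degree}
The unconditional argument uses the degree essentially only in Lemma \ref{mean} and in the density estimate behind \eqref{crude}. An analogue of Lemma \ref{mean} in degree three would include a bound of Lindel\"of strength for the second moment, which to our knowledge is open.

\begin{thebibliography}{99}

\bibitem{AB} L.-P. Arguin and E. Bailey, Large deviation estimates of Selberg's central limit theorem and applications, \textit{Int. Math. Res. Not.} (2023).

\bibitem{ABR} L.-P. Arguin, E. Bailey and A. Roberts, Conditional upper bounds for large deviations and moments of the Riemann zeta function, \texttt{arXiv:2604.25579}.

\bibitem{FHK} L.-P. Arguin, P. Bourgade and M. Radziwi\l\l, The Fyodorov--Hiary--Keating conjecture. I, \texttt{arXiv:2007.00988}.

\bibitem{AC} L.-P. Arguin and N. Creighton, Lower bounds for the large deviations and moments of the Riemann zeta function on the critical line, \texttt{arXiv:2603.01711}.

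\bibitem{BLTZ} O. Beckwith, D. Liu, J. Thorner and A. Zaharescu, A zero density estimate and fractional imaginary parts of zeros for $GL_2$ $L$-functions, \texttt{arXiv:2103.01956}.

\bibitem{BH} E. Bombieri and D. A. Hejhal, On the distribution of zeros of linear combinations of Euler products, \textit{Duke Math. J.} \textbf{80} (1995), 821--862.

\bibitem{Fu} A. Fujii, On the zeros of Dirichlet $L$-functions. I, \textit{Trans. Amer. Math. Soc.} \textbf{196} (1974), 225--235.

\bibitem{H1} M. V. Hagen, Sharp conditional moment bounds for products of $L$-functions, \texttt{arXiv:2409.19780}.

\bibitem{H2} M. V. Hagen, Sharp unconditional moment bounds for products of $L$-functions, \texttt{arXiv:2609.11619}.

\bibitem{HH} M. V. Hagen and W. Heap, Asymptotics in Selberg's central limit theorem, \texttt{arXiv:2612.30998}.

\bibitem{Hc} G. Harcos, An additive problem in the Fourier coefficients of cusp forms, \textit{Math. Ann.} \textbf{326} (2003), 347--365.

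\bibitem{Ha} A. J. Harper, Sharp conditional bounds for moments of the Riemann zeta function, \texttt{arXiv:1305.4618}.

\bibitem{HRS} W. Heap, M. Radziwi\l\l\ and K. Soundararajan, Sharp upper bounds for fractional moments of the Riemann zeta function, \textit{Quart. J. Math.} \textbf{70} (2019), 1387--1396.

\bibitem{Hu} S. D. Hughes, Sharp tails for arguments of Dirichlet $L$-functions, \texttt{arXiv:2611.29424}.

\bibitem{IL} S. Inoue and J. Li, Joint value distribution of $L$-functions on the critical line, arXiv preprint, 2021.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, Hilbert's inequality, \textit{J. London Math. Soc.} (2) \textbf{8} (1974), 73--82.

\bibitem{Mo} Y. Motohashi, A note on the mean value of the Dedekind zeta-function of the quadratic field, \textit{Math. Ann.} \textbf{188} (1970), 123--127.

\bibitem{Ra} M. Radziwi\l\l, Large deviations in Selberg's central limit theorem, \texttt{arXiv:1108.5092}.

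\bibitem{RS} M. Radziwi\l\l\ and K. Soundararajan, Moments and distribution of central $L$-values of quadratic twists of elliptic curves, \textit{Invent. Math.} \textbf{202} (2015), 1029--1068.

\bibitem{Se} A. Selberg, Contributions to the theory of the Riemann zeta-function, in \textit{Collected Papers}, Vol. 1, Springer, 1989, 214--280.

\bibitem{So} K. Soundararajan, Moments of the Riemann zeta function, \textit{Ann. of Math.} (2) \textbf{170} (2009), 981--993.

\end{thebibliography}
\end{document}
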